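# Boxed Plane Partitions and the Arctic Curve of the q-Boson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scalar product of the phase model counts plane partitions in an $N\times N\times M$ box. In the $q$-boson model, whose point $q=0$ is the phase model, the partitions acquire Hall–Littlewood weights and the free-fermion structure is lost. We analyse large boxes for every $0<q<1$ and every fixed ratio $M/N$. We find the asymptotics of the scalar product up to a constant factor, and we determine all six arcs of the arctic curve. On each arc the frozen boundary has Tracy–Widom fluctuations. The answers are expressed through the equilibrium measure of a gas on the unit circle.

## I. Introduction

Plane partitions in a box are counted by MacMahon's product formula [1]. A large uniformly chosen one, viewed as a lozenge tiling of a hexagon, is frozen near the six corners. The frozen boundary tends to the inscribed ellipse [2] and fluctuates according to the Tracy–Widom law [3].

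Bogoliubov [4] identified MacMahon's formula with a scalar product of the phase model, and expressed the distribution of a corner stack through determinants. The phase model is the $q=0$ limit of the integrable $q$-boson model [5]. For $q\ne0$ the state vectors are given by Hall–Littlewood polynomials [6], and the scalar product counts boxed plane partitions [7] with the weights of Vuletić [8]. The product formula and the determinantal structure used in [2–4] are then unavailable.

The closest asymptotic result is due to Dimitrov [9]. He proved a Tracy–Widom law for the base of a Hall–Littlewood plane partition *without* a box, where the partition function factorizes. Among interacting models in bounded domains, the scalar product of the five-vertex model was analysed in [10]. Arctic curves of the domain-wall six-vertex model were established in [11, 12], and their fluctuations in [12]. These works rest on determinant formulas for the partition function. To our knowledge, neither the free energy nor the arctic curve of the boxed $q$-boson model has been found for any $0<q<1$.

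In this paper we obtain both, together with the fluctuations of the frozen boundary and of the corner stack considered in [4]. The results are stated in Section III.

Our analysis represents the boxed model as an average of complex Hall–Littlewood measures over a gas of $M$ points on the circle. For each configuration of the gas, Macdonald operators give Fredholm determinants, following the approach of [9, 13, 14]. A positivity inequality shows that rare configurations do not contribute. The saddle-point functions are not elementary, but the convexity of the pair potential determines enough of their geometry for a steepest descent analysis.

## II. Integrable q-boson model

Put $t=q^2=e^{-\tau}\in(0,1)$, $(x;t)_n=\prod_{j=0}^{n-1}(1-xt^j)$ and $(t)_n=(t;t)_n$. Each of the sites $0,\dots,M$ carries a Fock space with orthonormal basis $|n\rangle$. The operator $\phi^\dagger$ acts by $\phi^\dagger|n\rangle=(1-t^{n+1})^{1/2}|n+1\rangle$, and $\phi$ is its adjoint. The model is defined by [5]
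$$
L_j(u)=\begin{pmatrix}u^{-1}&\phi_j^\dagger\\ \phi_j&u\end{pmatrix},\qquad
L_M(u)\cdots L_0(u)=\begin{pmatrix}A(u)&B(u)\\ C(u)&D(u)\end{pmatrix}.
$$

A $k$-particle basis state is labelled by a partition $M\ge\lambda_1\ge\dots\ge\lambda_k\ge0$. The occupation number $n_j(\lambda)$ counts its parts equal to $j$. Set
$$
\mathcal N_\lambda=\prod_{j=0}^M(t)_{n_j(\lambda)},\qquad
\psi_{\lambda/\mu}=\prod_{j:\,n_j(\mu)=n_j(\lambda)+1}\bigl(1-t^{n_j(\mu)}\bigr).
$$
The operator $B(u)$ is a sum of alternating products $\phi^\dagger\phi\cdots\phi^\dagger$ on decreasing sites. Hence
$$
u^M\langle\lambda|B(u)|\mu\rangle=u^{2|\lambda|-2|\mu|}\,\psi_{\lambda/\mu}\,(\mathcal N_\lambda/\mathcal N_\mu)^{1/2}
$$
if $\lambda_1\ge\mu_1\ge\dots\ge\mu_{k-1}\ge\lambda_k$, and the matrix element vanishes otherwise. This is the branching rule of the Hall–Littlewood polynomials $P_\lambda$ [1, 6]. Since $C(1)=B(1)^\dagger$,
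$$
S(N,M):=\langle0|C(1)^NB(1)^N|0\rangle=\sum_{\lambda\subseteq M^N}\mathcal N_\lambda P_\lambda(1^N)^2 .\tag{1}
$$

## III. Scalar products and plane partitions

Let $\pi$ be a plane partition in the $N\times N\times M$ box. Its diagonals are $\lambda^k_i=\pi_{i,i+N-k}$ and $\tilde\lambda^k_i=\pi_{i+N-k,i}$, where $1\le i\le k\le N$. The sum (1) is the total of the weights
$$
\mathcal N_{\lambda^N}\prod_{k=1}^N\psi_{\lambda^k/\lambda^{k-1}}\psi_{\tilde\lambda^k/\tilde\lambda^{k-1}} .\tag{2}
$$
Denote the corresponding probability measure by $\mathbb P$. At $t=0$ it is uniform. Omitting the factor $(t)_{n_0(\lambda^N)}$ gives Vuletić's weight.

The $k$-th vertical line of the hexagon has $M+k$ sites, and the sites $\lambda_i^k+k-i$ carry horizontal lozenges. The line begins either with $\lambda^k_k$ vacant sites or with $n_0(\lambda^k)$ occupied ones. Exactly one of these numbers is nonzero, so the depth of the frozen corner on this line is
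$$
X_k=\lambda^k_k+n_0(\lambda^k).
$$
The weight (2) is invariant under transposition and under the reflection $j\mapsto M-j$ of the sites. Thus the variables $X_k$ describe one quarter of the frozen boundary, and the other three quarters have the same law.

Fix a rational $m>0$ and let $N\to\infty$ with $M=mN$. Define
$$
V(\theta)=-\log|1-e^{i\theta}|^2,\qquad
W(\theta)=-\log|(e^{i\theta};t)_\infty|^2=\sum_{n\ge1}\frac{2\cos n\theta}{n(1-t^n)} .
$$
Let $\rho$ be the measure of mass $m$ on the unit circle that minimizes
$$
I(\rho)=\int V\,d\rho+\frac12\iint W(\theta-\theta')\,d\rho(\theta)\,d\rho(\theta').
$$
With $u=e^{i\theta}$, put
$$
g(w)=\int\frac{w\,d\rho(u)}{w-u},\qquad h(w)=\sum_{n\ge0}g(t^nw),\qquad h_0(w)=\frac w{1-w},\qquad \kappa_*=h'(0).
$$
We shall see that $0<\kappa_*<1$. For $0\le\kappa\le1$ define
$$
\Phi(w)=\begin{cases}g(w)-\kappa\,[h_0(w)-h_0(tw)],&\kappa<\kappa_*\quad\text{(case I)},\\ h(w)-\kappa h_0(w),&\kappa\ge\kappa_*\quad\text{(case II)},\end{cases}
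\qquad \xi(\kappa)=\sup_{-1<w<1}\Phi(w).\tag{3}
$$
For $\kappa\ne0,\kappa_*,1$ the supremum is attained at a single point $w_c\neq0$, and $d=\bigl(-\tfrac12w_c^2\Phi''(w_c)\bigr)^{1/3}$ is positive.

We shall prove the following statements for all $0<t<1$ and all rational $m>0$.

**(A)** *There is a constant $C(m,t)>0$ such that*
$$
S(N,M)=C(m,t)\,N^{-1/12}e^{-N^2I(\rho)}\,(1+o(1)).
$$

**(B)** *The arctic curve is the graph of $\xi$ together with its reflections:*
$$
\max_{1\le k\le N}\bigl|X_k/N-\xi(k/N)\bigr|\to0\quad\text{in probability}.
$$

**(C)** *Let $0<\kappa<1$, $\kappa\ne\kappa_*$ and $k=\lfloor\kappa N\rfloor$. For every real $x$,*
$$
\mathbb P\Bigl(\frac{N\xi(\kappa)-X_k}{d\,N^{1/3}}\le x\Bigr)\to F_2(x)=\det(1-K_{\rm Ai})_{L^2(x,\infty)},
$$
*where $F_2$ is the GUE Tracy–Widom distribution* [15].

**(D)** *The rescaled corner stack $(\pi_{1N}-M/2)/\sqrt N$ converges in law to a centred Gaussian variable of variance $g'(1)$.*

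All four statements also hold for Vuletić's weights, with another constant in (A). We do not treat boxes with a non-square base, or the fluctuations at $\kappa=\kappa_*$ and $\kappa=1$.

The curve (3) is an envelope of lines, as in the tangent method [16], although we do not use that method. It touches a side of the hexagon at $\kappa=\kappa_*$. At $t=0$ one has $g=h=\frac12\bigl(m+\zeta-\sqrt{\zeta^2+m^2+2m}\bigr)$ with $\zeta=(1+w)/(1-w)$. Then (3) gives $2\xi=m+\kappa-\sqrt{m(m+2)\kappa(2-\kappa)}$, which is the ellipse of [2]. The curve does depend on $t$: as $m\to0$ the measure $\rho/m$ concentrates at the minimum $u=-1$ of $V$, so $\kappa_*/m\to1/(1-t)$.

## IV. State vectors and q-Whittaker functions

We first remove the factors belonging to the two end sites. Let $\mathcal N^\circ_\lambda=\prod_{j=1}^{M-1}(t)_{n_j(\lambda)}$, and define $S^\circ$ and $\mathbb P^\circ$ by (1) and (2) with $\mathcal N^\circ$ in place of $\mathcal N$. These factors are restored in Section VIII.

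Let $\Psi_\lambda(z)=P_{\lambda'}(z_1,\dots,z_M;t,0)$ be the Macdonald polynomial with parameters $(t,0)$, indexed by the conjugate partition. This is a $q$-Whittaker function with base $t$. Put $\Pi(w)=\prod_j(1+wz_j)$. The dual Cauchy identity, its skew form, and the orthogonality on the torus read [1, VI.5 and VI.9]
$$
\sum_\lambda P_\lambda(x)\Psi_\lambda(z)=\prod_i\Pi(x_i),\qquad
\sum_\mu P_{\mu/\lambda}(x)\Psi_\mu(z)=\Psi_\lambda(z)\prod_i\Pi(x_i),\tag{4}
$$
$$
\frac{(t)_\infty^{M-1}}{M!}\oint\Psi_\lambda\overline{\Psi_\mu}\prod_{i\ne j}(z_i/z_j;t)_\infty\prod_j\frac{dz_j}{2\pi iz_j}=\delta_{\lambda\mu}\,\mathcal N^\circ_\lambda .\tag{5}
$$
Write $w_j=-1/z_j=e^{i\theta_j}$, so that $\Pi(w)=\prod_j(1-w/w_j)$. Applying (5) to $\Pi(1)^N$ gives
$$
S^\circ=\frac{(t)_\infty^{M-1}}{M!}\int\exp\Bigl(-N\sum_jV(\theta_j)-\sum_{i<j}W(\theta_i-\theta_j)\Bigr)\prod_j\frac{d\theta_j}{2\pi}.\tag{6}
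$$
We denote the normalized average over this gas by $\langle\,\cdot\,\rangle$.

Let $\mathcal O$ be a function of partitions with $k\le N$ parts, with $|\mathcal O|\le1$. Define
$$
D_{\mathcal O}(z)=\Pi(1)^{-k}\sum_\lambda\mathcal O(\lambda)P_\lambda(1^k)\Psi_\lambda(z).
$$
This is an expectation with complex weights, and it need not be bounded in $z$. Nevertheless,
$$
\mathbb E^\circ\mathcal O(\lambda^k)=\langle D_{\mathcal O}\rangle,\qquad\langle|D_{\mathcal O}|^2\rangle\le1 .\tag{7}
$$
Indeed, by (4) we have $\Pi(1)^ND_{\mathcal O}=\sum_\mu c_\mu\Psi_\mu$, where
$$
c_\mu=\sum_\lambda\mathcal O(\lambda)P_\lambda(1^k)P_{\mu/\lambda}(1^{N-k}).
$$
The branching coefficients are nonnegative, so $|c_\mu|\le P_\mu(1^N)$. By (5),
$$
S^\circ\langle D_{\mathcal O}\rangle=\sum_\mu\mathcal N^\circ_\mu c_\mu P_\mu(1^N),\qquad
S^\circ\langle|D_{\mathcal O}|^2\rangle=\sum_\mu\mathcal N^\circ_\mu|c_\mu|^2\le S^\circ ,
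$$
which proves (7).

The inequality in (7) is a form of reflection positivity, and it supplies uniform integrability. Therefore, *if $D_{\mathcal O}$ converges in probability to a constant, then $\mathbb E^\circ\mathcal O(\lambda^k)$ converges to the same constant.*

## V. Correlation functions

We use a different observable in each case of (3). For an integer $s$, with $0\le s\le M$ in case I, set:

| | $Y$ | $\mathcal O_s(\lambda)$ | $F(w)$ | $\chi(a)$ |
|---|---|---|---|---|
| I | $\lambda_k$ | $t^{\sum_i(s-\lambda_i)_+}$ | $\bigl(\frac{1-w}{1-tw}\bigr)^k\Pi(w)$ | $\mathbf 1_{a<s}$ |
| II | $n_0(\lambda)$ | $1/(-t^{n_0-s};t)_\infty$ | $(1-w)^kH(w)$ | $1/(1+t^{s-a})$ |

Here $H(w)=\prod_{n\ge0}\Pi(t^nw)$. In both cases
$$
0\le\mathcal O_s\le1,\qquad|\mathcal O_s-\mathbf 1_{Y\ge s}|\le t^{|Y-s|}/(1-t).\tag{8}
$$
For integers $a,b\ge0$ define
$$
K_0(a,b)=-[w^a]\,F(w)\operatorname*{Res}_{w'=1}\frac{w'^{\,b}}{F(w')(w'-w)},
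$$
where $[w^a]$ denotes a Taylor coefficient at zero. Put $K=K_0$ in case I and $K=1-K_0$ in case II. We claim that, whenever $\Pi(1)\ne0$,
$$
D_{\mathcal O_s}=\det(1-\chi K)=\sum_{n\ge0}\frac{(-1)^n}{n!}\sum_{a_1,\dots,a_n\ge0}\det\bigl[\chi(a_i)K(a_i,a_j)\bigr].\tag{9}
$$

*Case I.* Invert both parameters in Macdonald's operators [1, VI.3–4], which leaves the polynomials unchanged. In the $q$-Whittaker limit one obtains
$$
\sum_{|J|=s}\ \prod_{i\in J,\,j\notin J}\frac{z_i}{z_i-z_j}\ \Psi_\lambda\big|_{z_i\to z_i/t,\ i\in J}=t^{-\lambda'_1-\dots-\lambda'_s}\,\Psi_\lambda .
$$
Now $\lambda'_1+\dots+\lambda'_s=ks-\sum_i(s-\lambda_i)_+$. Applying this operator to $\Pi(1)^k$ therefore gives
$$
D_{\mathcal O_s}=\sum_{|J|=s}\ \prod_{i\in J}\Bigl(\frac{1-tw_i}{1-w_i}\Bigr)^k\prod_{i\in J,\,j\notin J}\frac1{1-w_i/w_j}
=\det\Bigl[-\sum_j\operatorname*{Res}_{w=w_j}\frac{w^{b-a-1}}{F(w)}\Bigr]_{a,b=0}^{s-1}.
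$$
The second equality is the Cauchy–Binet formula. By continuity we may assume that the $w_j$ are distinct.

There is no residue at infinity, since $s\le M$. So each entry is the sum of the residues at $0$ and $1$. The residues at $0$ form the unitriangular matrix $\bigl([w^{a-b}]F^{-1}\bigr)$. Multiply on the left by its inverse $\bigl([w^{a-b}]F\bigr)$ and use
$$
\sum_{j=0}^a\bigl([w^{a-j}]F\bigr)\,w'^{\,-j-1}=[w^a]\frac{F(w)}{w'-w}.
$$
The matrix becomes $\delta_{ab}-K_0(a,b)$, which proves (9). This last step is a finite version of the passage from Toeplitz to Fredholm determinants in [17].

*Case II.* Here (9) is a form of Borodin's matching of Macdonald and Schur observables [14]. We derive it directly. The generating function of the Hall–Littlewood operators is [1, VI.3–4]
$$
\det[x_i^j]^{-1}\det\bigl[x_i^j(1+\zeta t^jT_i)\bigr],\qquad1\le i\le k,\quad0\le j<k,
$$
where $T_i$ sets $x_i=0$. Its eigenvalue on $P_\lambda(x_1,\dots,x_k)$ is $(-\zeta;t)_{n_0(\lambda)}$.

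Apply this operator to the first identity in (4), divide by $\prod_i\Pi(x_i)$, and let all $x_i\to1$. The complex expectation of $(-\zeta;t)_{n_0}$ is then $\det(1+\zeta R)$. Here $R$ acts on polynomials $p$ of degree less than $k$, and $Rp$ is the Taylor polynomial of degree $k-1$ of $p(tw)/\Pi(w)$ at $w=1$.

On the Hardy space of the disc $|w|<2$, the operator $\mathcal Tf(w)=f(tw)$ is of trace class. By Hermite's interpolation formula, $K_0$ is the matrix of the rank $k$ projection that sends $f$ to $H$ times the Taylor polynomial of $f/H$ at $1$. Since $H(tw)=H(w)/\Pi(w)$, we have $K_0\mathcal T(Hp)=H\,Rp$. Therefore
$$
\det(1+\zeta R)=\det(1+\zeta\mathcal TK_0)=(-\zeta;t)_\infty\det\Bigl(1-\frac{\zeta\mathcal T}{1+\zeta\mathcal T}(1-K_0)\Bigr).
$$
Setting $\zeta=t^{-s}$ proves (9).

We shall need $K_0$ as a contour integral. Let $\gamma$ have index one about $0$, and in case I let it lie in $|w|<1/t$. Let $\gamma'$ have index one about $1$ and index zero about the other zeros of $F$. The residue theorem gives
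$$
K_0(a,b)=\frac1{2\pi i}\oint_\gamma\operatorname{ind}_{\gamma'}(w)\,w^{b-a-1}dw-\frac1{(2\pi i)^2}\oint_\gamma\oint_{\gamma'}\frac{F(w)\,w'^{\,b}}{F(w')\,w^{a+1}}\,\frac{dw'\,dw}{w'-w}.\tag{10}
$$
The two contours may cross transversally.

## VI. Equilibrium measure

Both $V$ and $W$ are strictly convex on $(0,2\pi)$. For $V$ this is immediate. For $W$, write $W=\frac12V-\log\Theta$, where $\Theta(\theta)=2\sin\frac\theta2\prod_{n\ge1}|1-t^ne^{i\theta}|^2$. Jacobi's imaginary transformation gives
$$
\Theta(\theta)=\mathrm{const}\cdot e^{\theta(2\pi-\theta)/(2\tau)}\prod_{n\ge0}\bigl(1-e^{-2\pi(2\pi n+\theta)/\tau}\bigr)\bigl(1-e^{-2\pi(2\pi n+2\pi-\theta)/\tau}\bigr),
$$
and every factor is log-concave on $(0,2\pi)$.

The Fourier coefficients of $W$ are positive, so the minimizer $\rho$ is unique and hence symmetric. By the usual variational conditions [18], the function $E=V+W*\rho$ equals a constant on the support and is at least that constant elsewhere. In particular the support avoids $\theta=0$.

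Off the support $E$ is strictly convex. An interior gap would force $E$ below the constant, so there is none. Thus the support is an arc
$$
\Gamma=\{e^{i\theta}:\theta_0\le\theta\le2\pi-\theta_0\},\qquad0<\theta_0<\pi,
$$
and the inequality for $E$ is strict outside $\Gamma$.

Put $W_+=W-V$, an analytic periodic function. In the variable $x=\cot(\theta/2)$, the variational conditions say that $\mu=\rho/m$ is the ordinary equilibrium measure of the analytic potential
$$
\mathcal V(x)=(1+m^{-1})\log(1+x^2)+m^{-1}(W_+*\rho)(\theta).
$$
Its support is an interval $[x_-,x_+]$. The standard one-interval solution shows that its density is an analytic function divided by $\sqrt{(x-x_-)(x_+-x)}$. The variational inequality forces that function to vanish at $x_\pm$. So the density is $r(x)\sqrt{(x-x_-)(x_+-x)}$ with $r$ analytic and nonnegative.

Moreover, $r>0$ on $[x_-,x_+]$. At a zero $\theta_1$ of $r$ the density would be $O(|\theta-\theta_1|^{3/2})$ and would have a Hölder continuous derivative. Then
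$$
E''(\theta_1)=V''(\theta_1)+\int W''(\theta_1-\theta)\,d\rho(\theta)>0,
$$
the integral being absolutely convergent. This contradicts the constancy of $E$ on the support.

We have verified the hypotheses of Borot and Guionnet [19, Propositions 1.1, 1.2 and 2.1]: analyticity, $\liminf\mathcal V/(2\log|x|)>1$, one interval of support, a strict variational inequality, and $r>0$. For the ensemble with weight $\prod_{i<j}(x_i-x_j)^2\prod_je^{-M\mathcal V(x_j)}$ on $\mathbb R^M$, their results give the following.

1. The partition function is $Z_M=C\,M!\,(2\pi)^MM^{-1/12}e^{-M^2\mathcal E}(1+o(1))$, where $C>0$ and $\mathcal E=\int\mathcal V\,d\mu-\iint\log|x-x'|\,d\mu\,d\mu$. This is their expansion relative to the Gaussian integral, whose odd orders vanish for the squared Vandermonde determinant.
2. With probability tending to one, all points lie in any fixed interval containing $[x_-,x_+]$ in its interior.
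3. Conditionally on this event, the joint cumulants of $\sum_j(u-x_j)^{-1}-M\int(u-x)^{-1}d\mu$ converge locally uniformly for $u$ off that interval. The cumulants of order at least three tend to zero.

We compare the gas (6) with this ensemble by linearizing the smooth interaction, as in [20]. A general expansion theory for such gases is given in [21]. Put
$$
\Delta(f)=\sum_jf(w_j)-N\int f\,d\rho,\qquad Q=\sum_{n\ge1}\frac{t^n|\Delta(w^n)|^2}{n(1-t^n)}\ge0 .
$$
Since $W_+(0)=-2\log(t)_\infty$,
$$
\sum_{i<j}W_+(\theta_i-\theta_j)=Q+N\sum_j(W_+*\rho)(\theta_j)-\frac{N^2}2\iint W_+\,d\rho\,d\rho+M\log(t)_\infty .
$$
Let $\widehat{\mathbb E}$ denote expectation in the ensemble on the line. Changing variables in (6) gives
$$
S^\circ=\frac{2^{M^2+2NM}}{(t)_\infty}\exp\Bigl(\frac{N^2}2\iint W_+\,d\rho\,d\rho\Bigr)\frac{Z_M}{M!\,(2\pi)^M}\,\widehat{\mathbb E}e^{-Q},\qquad
\langle f\rangle=\frac{\widehat{\mathbb E}\,fe^{-Q}}{\widehat{\mathbb E}\,e^{-Q}} .\tag{11}
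$$

For a neighbourhood $\mathcal U$ of $\Gamma$, let $\|\Delta\|_{\mathcal U}$ be the supremum of $|\Delta(f)|$ over holomorphic $f$ bounded by one on $\mathcal U$. We set it to infinity if some $w_j\notin\mathcal U$. By properties 2 and 3 and Cauchy's formula, $\|\Delta\|_{\mathcal U}$ is tight in the ensemble on the line, and the variables $\Delta(w^n)$ converge jointly in law.

For small $\mathcal U$ we have $|\Delta(w^n)|\le t^{-n/4}\|\Delta\|_{\mathcal U}$. So $Q$ converges in law to a finite variable, and $\widehat{\mathbb E}e^{-Q}$ has a positive limit. The terms of order $N^2$ in (11) add up to $-N^2I(\rho)$, and we obtain
$$
S^\circ=C^\circ N^{-1/12}e^{-N^2I(\rho)}(1+o(1)),\qquad C^\circ>0.\tag{12}
$$
The density $e^{-Q}/\widehat{\mathbb E}e^{-Q}$ is bounded uniformly in $N$. Hence *$\|\Delta\|_{\mathcal U}$ is tight in the gas (6) for every $\mathcal U$.*

## VII. Saddle points and contours

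Throughout this section $0<\kappa<1$. The limit of $N^{-1}\log|F|$ is
$$
U(w)=\begin{cases}\int\log|1-w/u|\,d\rho(u)+\kappa\log\bigl|\frac{1-w}{1-tw}\bigr|&\text{(case I)},\\[1mm]\sum_{n\ge0}\int\log|1-t^nw/u|\,d\rho(u)+\kappa\log|1-w|&\text{(case II)}.\end{cases}
$$
The *cuts* are $\Gamma$ in case I and the arcs $t^{-n}\Gamma$, $n\ge0$, in case II. The function $U$ is invariant under conjugation and continuous across the cuts. It is subharmonic except at $w=1/t$ in case I. Its angular derivative is $\partial_\theta U=-\operatorname{Im}\Phi$. We write $U_y=U-y\log|w|$.

*Boundary values.* For $w=e^{i\theta}$ with $0<\theta<\pi$,
$$
\operatorname{Im}h=\tfrac12(W*\rho)',\qquad\operatorname{Im}g=\tfrac12(V*\rho)',\qquad\operatorname{Im}h_0=\tfrac12\cot\tfrac\theta2=-\tfrac12V' .
$$
By convexity and symmetry, $\operatorname{Im}h$ and $\operatorname{Im}g$ increase strictly from zero on $[0,\theta_0]$. On $\Gamma$ the equation $E'=0$ gives $\operatorname{Im}h=\operatorname{Im}h_0$. Thus $\operatorname{Im}h/\operatorname{Im}h_0$ increases strictly from $0$ to $1$ and then stays equal to $1$.

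Let $f$ be any of $g,h,h_0,\Phi$, and let $\beta_f(\alpha)$ be the ratio $\operatorname{Im}f/\operatorname{Im}h_0$ at $e^{i\alpha}$. Expansion in a sine series gives, for $|w|<1$,
$$
f(w)=\int_0^\pi\frac{w\,\beta_f(\alpha)\,d\sigma(\alpha)}{1-pw+w^2},\qquad p=2\cos\alpha,\qquad d\sigma=\frac{1+\cos\alpha}\pi\,d\alpha .\tag{13}
$$
It follows that $0<\kappa_*<1$, and that $0<\operatorname{Im}h<\operatorname{Im}h_0$ in the upper half-disc. Since $g(w)=h(w)-h(tw)$, on the upper half of $\Gamma$ we have
$$
\operatorname{Im}g(w)>\operatorname{Im}[h_0(w)-h_0(tw)]=\frac{\cosh\tau-1}{\cosh\tau-\cos\theta}\operatorname{Im}h_0(w)>0 .
$$
The equality here holds on the whole semicircle, and the fraction decreases with $\theta$. Consequently, in both cases *the function $\beta=\beta_\Phi$ increases strictly from $-\kappa$ on $(0,\theta_0]$ and is positive on $[\theta_0,\pi)$.* As a function of $p$ it changes sign once, from plus to minus, at a point $p_0$. In case II it is monotone throughout.

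We also have
$$
\operatorname{Im}\Phi>0\quad\text{on the parts of the cuts in the open upper half-plane.}\tag{14}
$$
For $\Gamma$ this was just shown. For the other cuts, (13) and the identity $g(1/\bar w)=m-\overline{g(w)}$ show that $\operatorname{Im}g\ge0$ in the upper half-plane. For $w$ in the upper half of $\Gamma$ we therefore get
$$
\operatorname{Im}h(t^{-n}w)\ge\operatorname{Im}h(w)=\operatorname{Im}h_0(w)\ge\operatorname{Im}h_0(t^{-n}w)>0,
$$
which proves (14) because $\kappa<1$.

*The saddle point.* By (13),
$$
\Phi'(w)=(1-w^2)\int\frac{\beta\,d\sigma}{(1-pw+w^2)^2}.
$$
Differentiating the integrand multiplies it by $2(p-2w)/(1-pw+w^2)$, which increases strictly with $p$ when $-1<w<1$. The sign pattern of $\beta$ thus gives $\Phi''<0$ at every zero of $\Phi'$ in $(-1,1)$. So there is at most one such zero. For $\kappa=\kappa_*$ it is $w=0$, for either expression in (3). Hence $\xi$ is continuous on $[0,1]$, being a finite supremum of affine functions on each of $[0,\kappa_*]$ and $[\kappa_*,1]$.

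From now on $\kappa\ne\kappa_*$. In case I, $\Phi'(0)=(1-t)(\kappa_*-\kappa)>0$ and $\Phi\to-\infty$ as $w\to1$, so $0<w_c<1$. In case II, $\Phi'(0)=\kappa_*-\kappa<0$. Also $\Phi'>0$ near $-1$, because $\beta=1-\kappa$ near $p=-2$ and $\int(2+p)^{-2}d\sigma=\infty$. So $-1<w_c<0$.

In both cases $\xi=\Phi(w_c)>0$, and in case I also $\xi<g(1)=m/2$. In the coordinate $w=w_ce^v$,
$$
\int_0^v\bigl(\Phi(w_ce^{v'})-\xi\bigr)dv'=-\tfrac13d^3v^3+O(v^4).\tag{15}
$$
The real part of the left side is $U_\xi(w)-U_\xi(w_c)$.

*Circles.* We next show that *on each circle $|w|=r\le|w_c|$ the function $U$ decreases strictly as one moves away from the point $r\operatorname{sgn}w_c$.* With $J=w+1/w$, formula (13) gives
$$
\frac{\operatorname{Im}\Phi(w)}{\operatorname{Im}h_0(w)}=\int\beta\,d\nu_w,\qquad d\nu_w=\frac{(r^{-1}-r)\,|J-2|}{|J-p|^2}\,d\sigma .\tag{16}
$$
Here $\nu_w$ is a probability measure. For real $w$ the ratio is understood as $\Phi'(w)/h_0'(w)$.

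Take two points of the circle with arguments $0\le\theta_1<\theta_2\le\pi$. Put
$$
T=\frac{|J_2-2|}{|J_1-2|}>1,\qquad \mathcal R(p)=\frac{d\nu_2}{d\nu_1}=T\,\frac{|J_1-p|^2}{|J_2-p|^2}.
$$
For $1/T<\ell\le1$, the difference $\mathcal R-\ell$ has the sign of a quadratic polynomial in $p$ with positive leading coefficient and a negative value at $p=2$. Hence on $p<2$ it changes sign exactly once, from plus to minus.

In case II take $\ell=1$, with sign change at $p_1$. This point lies in $(-2,2)$, since both measures have mass one. The monotonicity of $\beta$ gives
$$
\int\beta\,d\nu_2-\int\beta\,d\nu_1=\int\bigl(\beta-\beta(p_1)\bigr)(\mathcal R-1)\,d\nu_1>0 .\tag{17}
$$
So the ratio (16) increases strictly with $\theta$. It is nonpositive at $\theta=\pi$, because $\Phi'(-r)\le0$. Thus $\operatorname{Im}\Phi<0$ on the upper semicircle, as required.

In case I take $\theta_1=0$, so that $\int\beta\,d\nu_1\ge0$. For $p<2$ we have $|J_2-p|\le|J_2-2|+2-p<T(J_1-p)$. Hence $\mathcal R(p_0)>1/T$, and there are two possibilities.

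- If $\ell=\mathcal R(p_0)\le1$, then $\beta\,(\mathcal R-\ell)\ge0$, so $\int\beta\,d\nu_2>\ell\int\beta\,d\nu_1\ge0$.
- If $\mathcal R(p_0)>1$, then $\mathcal R-1$ changes sign at some $p_1\in(p_0,2)$. The function $\beta$ is monotone where it is negative, so $\beta-\beta(p_1)$ changes sign only at $p_1$, and (17) holds.

Either way $\operatorname{Im}\Phi>0$ on the upper semicircle, as required.

*Avoiding the cuts.* By (14), $U_y$ increases along the upper half of each cut towards its tip. Suppose that a path in the upper half-plane has its ends off the cuts and satisfies $U_y>\ell$. Replace its portion between the first and last visits to a cut by a close detour around the tip. The new path still satisfies $U_y>\ell$, and after finitely many such steps it avoids all cuts.

Similarly, suppose that a path from the positive to the negative axis satisfies $U_y<\ell$. Stop it just before it first meets a cut, and continue beside that cut to the negative axis. The inequality is preserved.

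*Contours through $w_c$.* Fix a small $\delta>0$. Let $\gamma$ consist of the segments $v\in e^{\pm2\pi i/3}[0,\delta]$ and the long arc of the circle $|w|=|w_c|e^{-\delta/2}$ joining their ends.

Let $\gamma'$ begin with the segments $v\in e^{\pm\pi i/3}[0,\delta]$. For small $\eta>0$, the upper end lies in the set $\{|w|>|w_c|,\ U_\xi>U_\xi(w_c)+\eta\}$. On the circle $|w|=|w_c|$ we know that $U_\xi\le U_\xi(w_c)$. By the maximum principle, the component containing this end is unbounded or, in case I, contains $1/t$. Since $U_\xi\to+\infty$ at infinity, the component contains real points greater than $1$.

Join the end to such a point, other than $1/t$, within the component. Fold the path into the upper half-plane, move it off the real axis except at its final point, and make it avoid the cuts. This path and its conjugate complete $\gamma'$.

Suitably oriented, $\gamma'$ has index one about $1$ and index zero about the cuts. Its index about the disc $|w|<|w_c|$ is zero in case I and one in case II. By (15) and the construction, there is $c>0$ such that
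$$
U_\xi(w)-U_\xi(w_c)\le-c|w-w_c|^3\ \text{ on }\gamma,\qquad
U_\xi(w)-U_\xi(w_c)\ge c|w-w_c|^3\ \text{ on }\gamma' .\tag{18}
$$

*Further contours in case II.* In this case $\chi(a)$ does not vanish for $a>s$, so we need contours for larger indices as well. For every $y>0$ and $\eta>0$ there are contours $\gamma_y$ and $\gamma'_y$, avoiding $0$, $1$ and the cuts, such that
$$
\max_{\gamma_y}U_y<\min_{\gamma'_y}U_y+\eta .\tag{19}
$$
Here $\gamma_y$ has index one about $0$, while $\gamma'_y$ has index one about $1$ and index zero about the cuts.

To see this, note that $U_y\to+\infty$ at $0$ and at infinity. Choose a closed upper half-annulus, with inner radius below $1/2$ and outer radius above $1$, whose two semicircles avoid the cuts and satisfy $U_y>\max_{|w|=1/2}U_y$. Let $\ell_*$ be the supremum of the levels $\ell$ for which a path in the half-annulus with $U_y>\ell$ joins the semicircles. It is finite and at most $\max_{|w|=1/2}U_y$.

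Take such a path at level $\ell_*-\eta/2$ and extend it along the semicircles to the positive axis. By planar duality, applied on a fine grid to the continuous function $e^{U_y}$, another path joins the two real sides of the half-annulus within $\{U_y<\ell_*+\eta/2\}$. Move both paths off the real axis except at their ends, make them avoid the cuts and the point $1$, and add their conjugates. The first gives $\gamma_y'$ and the second gives $\gamma_y$.

The strict inequality (19) persists for nearby $y$. So finitely many pairs of contours serve all $y$ in a compact subinterval of $(0,\infty)$.

## VIII. Boxed plane partitions and the Tracy–Widom law

Let $k=\lfloor\kappa N\rfloor$, $\omega=dN^{1/3}$ and $s=\lfloor N\xi-\omega x\rfloor$. We show that the determinant (9) tends to $F_2(x)$ in probability.

Only finitely many contours will be used. Choose a simply connected neighbourhood $\mathcal U$ of $\Gamma$ so thin that they stay away from $\mathcal U$, and in case II from every $t^{-n}\mathcal U$. By Section VI it suffices to treat sequences of configurations with $\|\Delta\|_{\mathcal U}$ bounded. For these, the contours are admissible in (10), and on them
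$$
\log|F(w)|=NU(w)+O(1).\tag{20}
$$
Near $w_c$ we also have $wF'(w)/F(w)=N\Phi(w)+O(1)$.

Separate $\gamma$ and $\gamma'$ at $w_c$ by replacing their corners with segments on $\operatorname{Re}v=-1/\omega$ and $\operatorname{Re}v=1/\omega$, respectively. The first term of (10) is then $0$ in case I and $\delta_{ab}$ in case II. So $K$ is the double integral in (10), with a minus sign in case I and a plus sign in case II. The contour $\gamma'$ passes $w_c$ with $\operatorname{Im}v$ decreasing in case I and increasing in case II, which compensates this sign.

Let $a=N\xi-\omega x_1+O(1)$ and $b=N\xi-\omega x_2+O(1)$. Rescale $v$ by $\omega$. By (15), (18) and (20), dominated convergence gives
$$
\omega\,w_c^{a-b}K(a,b)\to\frac1{(2\pi i)^2}\int_{e^{-2\pi i/3}\infty}^{e^{2\pi i/3}\infty}\!dv\int_{e^{-\pi i/3}\infty}^{e^{\pi i/3}\infty}\!dv'\,\frac{e^{v'^3/3-x_2v'}}{e^{v^3/3-x_1v}\,(v'-v)}=K_{\rm Ai}(x_1,x_2).\tag{21}
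$$

It remains to dominate the series (9). For a small $\varepsilon>0$, call an index $a$ *near* if $a\le s+\varepsilon N$, and *far* otherwise. Put
$$
e(a)=\begin{cases}e^{-(s-a)/\omega},&a\le s,\\ t^{-(a-s)/4},&a>s.\end{cases}
$$

*Near indices.* Let $G(a)=|F(w_c)w_c^{-a}|$. By (18) and (20), on $\gamma$ we have
$$
|F(w)w^{-a}|\le C\,G(a)\exp\bigl(-cN|w-w_c|^3+C\omega|w-w_c|+(s-a)\operatorname{Re}v\bigr).
$$
For $a\le s$ the last term is at most $-(s-a)/\omega$. For $0<a-s\le\varepsilon N$, Young's inequality bounds it by $\frac c3N|w-w_c|^3+C\sqrt\varepsilon\,(a-s)$. Fix $\varepsilon$ so that $C\sqrt\varepsilon\le\tau/4$. The same reasoning applies on $\gamma'$, and we obtain
$$
|F(w)w^{-a}|\le C\,G(a)e(a)\,e^{-cN|w-w_c|^3/3},\qquad
\Bigl|\frac{w'^{\,b}}{F(w')}\Bigr|\le C\,\frac{e(b)}{G(b)}\,e^{-cN|w'-w_c|^3/3}.\tag{22}
$$
The distance between the contours is at least a constant times $1/\omega$. So for two near indices, integration gives
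$$
|K(a,b)|\le C\omega^{-1}e(a)e(b)\,G(a)/G(b).
$$

*Far indices.* These matter only in case II. We assign to each far $a$ a pair of contours such that
$$
\max|F(w)w^{-a}|\cdot\max|w'^{\,a}/F(w')|\le C\,t^{-(a-s)/2}=C\,e(a)^2,\tag{23}
$$
the maxima being taken over the first and the second contour respectively.

For $a>y_0N$, use a large circle that avoids the cuts and encloses $\gamma'$, together with $\gamma'$ itself. The left side of (23) is then at most $C^N$, so (23) holds if $y_0$ is large. For the remaining far indices use (19) with $y=a/N$ and $\eta=\varepsilon\tau/2$. Then (23) follows from (20).

By (23), we can choose $G(a)>0$ so that the two maxima are at most $CG(a)e(a)$ and $Ce(a)/G(a)$. After a small perturbation, the finitely many additional contours meet each other, and meet $\gamma$ and $\gamma'$, transversally and away from $w_c$.

Suppose that at least one of $a,b$ is far. Apply (10) with the first contour assigned to $a$ and the second contour assigned to $b$. The double integral is at most $Ce(a)e(b)G(a)/G(b)$. For $a\ne b$, the single integral is bounded by a constant times the sum of $|w|^{b-a}$ over the crossing points. It obeys the same bound, because
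$$
|w|^{b-a}=|F(w)w^{-a}|\,|w^b/F(w)|.
$$
For $a=b$, the single integral and the term $\delta_{ab}$ are $O(1)$, while $e(a)\ge1$.

*Convergence.* Put $f(a)=\omega^{-1/2}e(a)$ for near indices and $f(a)=\omega^{1/2}e(a)$ for far ones. For all indices that contribute to (9) we have shown that
$$
|K(a,b)|\le C\,\frac{G(a)}{G(b)}\,f(a)f(b).
$$
The factors $G$ cancel in the minors. The sum $\sum_a\chi(a)f(a)^2$ is bounded, and its part with $a>s$ is $O(\omega^{-1}+\omega\, t^{\varepsilon N/2})$.

By Hadamard's inequality, the $n$-th term of (9) is at most $C^nn^{n/2}/n!$, and the terms containing an index above $s$ have vanishing total. The remaining sums are Riemann sums over $(x,\infty)^n$ with an exponentially decaying majorant, and $\chi\to1$ there. By (21), $D_{\mathcal O_s}\to F_2(x)$.

Now (7) gives $\mathbb E^\circ\mathcal O_s\to F_2(x)$ for every $x$. Since $F_2$ is continuous and $\omega\to\infty$, the bound (8) yields $\mathbb P^\circ(Y\ge s)\to F_2(x)$. As $\xi>0$, with probability tending to one we have $Y>0$ and hence $X_k=Y$. This proves (C) for $\mathbb P^\circ$.

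For (D), take $k=1$ and $\mathcal O(\lambda)=e^{v\lambda_1}$, where $v=i\vartheta/\sqrt N$ and $\vartheta$ is real. Recall that $\lambda^1_1=\pi_{1N}$. By (4), $D_{\mathcal O}=\Pi(e^v)/\Pi(1)$. When $\|\Delta\|_{\mathcal U}$ is bounded,
$$
\log D_{\mathcal O}=N\int_0^vg(e^{v'})\,dv'+O(v)=\tfrac12Mv-\tfrac12g'(1)\vartheta^2+o(1).
$$
So (7), applied to $e^{-Mv/2}\mathcal O$, proves (D) for $\mathbb P^\circ$.

For (B), interlacing shows that $\lambda^k_k$ is nonincreasing in $k$, and that $n_0(\lambda^k)$ increases by $0$ or $1$ at each step. At every $\kappa\ne0,\kappa_*,1$ these two quantities, divided by $N$, converge in probability to the continuous functions $\xi\mathbf 1_{\kappa<\kappa_*}$ and $\xi\mathbf 1_{\kappa>\kappa_*}$. The end $k=1$ is covered by (D), since $\xi(0)=g(1)=m/2$. The end $k=N$ is covered by the bound on the steps. Monotonicity then makes the convergence uniform, which proves (B) for $\mathbb P^\circ$.

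Finally we restore the end sites. Choosing $\kappa\in(\kappa_*,1)$ shows that $n_0(\lambda^N)\ge n_0(\lambda^k)\to\infty$ in $\mathbb P^\circ$-probability. By reflection the same holds for $n_M(\lambda^N)$. So each of the bounded factors $(t)_{n_0(\lambda^N)}$ and $(t)_{n_M(\lambda^N)}$ tends in probability to $(t)_\infty$.

It follows that $S(N,M)/S^\circ\to(t)_\infty^2$, and that the total variation distance between $\mathbb P$ and $\mathbb P^\circ$ tends to zero. Together with (12), this proves (A)–(D). Restoring only the factor $(t)_{n_M(\lambda^N)}$ proves them for Vuletić's weights.

## References

1. I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford University Press (1995).
2. H. Cohn, M. Larsen and J. Propp, The shape of a typical boxed plane partition, New York J. Math. **4** (1998) 137.
3. J. Baik, T. Kriecherbauer, K. T.-R. McLaughlin and P. D. Miller, *Discrete Orthogonal Polynomials*, Ann. of Math. Studies **164** (2007).
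4. N. M. Bogoliubov, Boxed plane partitions as an exactly solvable boson model, arXiv:cond-mat/0503748.
5. N. M. Bogoliubov, A. G. Izergin and N. A. Kitanine, Correlation functions for a strongly correlated boson system, Nucl. Phys. B **516** (1998) 501.
6. N. V. Tsilevich, Quantum inverse scattering method for the q-boson model and symmetric functions, Funct. Anal. Appl. **40** (2006) 207.
7. M. Wheeler, Free fermions in classical and quantum integrable models, arXiv:1110.6703, Section 4.4; see also O. Foda and M. Wheeler, Hall–Littlewood plane partitions and KP, Int. Math. Res. Not. (2009).
8. M. Vuletić, A generalization of MacMahon's formula, Trans. Amer. Math. Soc. **361** (2009) 2789.
9. E. Dimitrov, KPZ and Airy limits of Hall–Littlewood random plane partitions, arXiv:1602.00727.
10. I. N. Burenev and A. G. Pronko, Thermodynamics of the five-vertex model with scalar-product boundary conditions, arXiv:2312.17565.
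11. A. Aggarwal, Arctic boundaries of the ice model on three-bundle domains, Invent. Math. **220** (2020) 611.
12. Y. Liao and J. Zhang, Arctic edge fluctuations of the domain-wall six-vertex model, arXiv:2612.09921.
13. A. Borodin and I. Corwin, Macdonald processes, Probab. Theory Related Fields **158** (2014) 225.
14. A. Borodin, Stochastic higher spin six vertex model and Macdonald measures, J. Math. Phys. **59** (2018) 023301.
15. C. A. Tracy and H. Widom, Level-spacing distributions and the Airy kernel, Commun. Math. Phys. **159** (1994) 151.
16. F. Colomo and A. Sportiello, Arctic curves of the six-vertex model on generic domains: the tangent method, J. Stat. Phys. **164** (2016) 1488.
17. A. Borodin and A. Okounkov, A Fredholm determinant formula for Toeplitz determinants, Integral Equations Operator Theory **37** (2000) 386.
18. E. B. Saff and V. Totik, *Logarithmic Potentials with External Fields*, Springer (1997).
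19. G. Borot and A. Guionnet, Asymptotic expansion of β matrix models in the one-cut regime, Commun. Math. Phys. **317** (2013) 447; arXiv:1107.1167.
20. F. Götze and M. Venker, Local universality of repulsive particle systems and random matrices, Ann. Probab. **42** (2014) 2207.
21. G. Borot, A. Guionnet and K. K. Kozlowski, Large-N asymptotic expansion for mean field models with Coulomb gas interaction, arXiv:1312.6664.
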